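# Closed Hilbert Modular Symbols and Non-vanishing of Twisted L-values

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove two non-vanishing theorems for the Hilbert modular symbols that compute twisted $L$-values. First, for any finite set of elliptic curves without complex multiplication over totally real fields, there are infinitely many Dirichlet characters for which all the twisted central $L$-values are non-zero. The same holds after twisting by totally real Artin representations. These $L$-functions have arbitrarily large degree over $\mathbb Q$, while the known analytic methods reach degree four. Second, for a semistable modular elliptic curve over a totally real field of even degree, the closed Hilbert modular symbols generate the period lattice at every prime satisfying explicit ordinarity and genericity conditions. Neither theorem has a hypothesis on ranks or Selmer groups. The proofs use anticyclotomic Iwasawa theory over cyclic extensions in which the growth of the residual Selmer group is controlled.

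## 0. Introduction

The classical modular symbols have two basic properties. They generate the homology of a modular curve relative to its cusps, and their pairings with a cusp form compute its central $L$-values twisted by Dirichlet characters [M1]. It follows that the twisted values cannot all vanish, either as complex numbers [Sh] or, under mild conditions, modulo a prime [AS].

Over a totally real field $F$ of degree $d>1$ the second property belongs to a special class of cycles, studied by Manin [M2]. Each is the $d$-dimensional flat joining two cusps, taken modulo a group of units. We call them *closed* symbols. For $d=2$, Horozov [Ho] introduced a larger system of Hilbert modular symbols, consisting of geodesic triangles and diangles, and proposed applying it to special values of $L$-functions. The closed symbols are those diangles whose two sides are identified by the Hilbert modular group. They satisfy no three-term relation, and the continued fraction proof of generation does not apply to them.

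Our aim is to recover the consequences of generation by a different route. The first result (Theorem 4.3) is the following.

*Let $E_1,\dots,E_r$ be elliptic curves without complex multiplication over totally real fields $F_1,\dots,F_r$. Let $\rho_i$ be an Artin representation of $F_i$ that factors through a totally real field. Then there are infinitely many Dirichlet characters $\chi$ such that*
$$L(E_i/F_i,\rho_i\otimes\chi,1)\neq0\qquad(i=1,\dots,r).$$

Here $\chi$ is a character of $\mathbb Q$. Thus the statement concerns the Dirichlet twists of Euler products over $\mathbb Q$ of degree $2[F_i:\mathbb Q]\dim\rho_i$.

The second result (Theorem 4.6) is integral.

*Let $E$ be a semistable modular elliptic curve without complex multiplication over a totally real field of even degree, and let $p$ be admissible (Definition 1.1). Then, for every choice of signs at infinity, the closed symbols generate the period lattice of the Hilbert newform of $E$ over $\mathbb Z_{(p)}$. Moreover, the twisted central values, divided by the canonical period, take arbitrarily small $p$-adic valuations.*

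Let us compare this with earlier work. Central non-vanishing of Dirichlet twists is known for $GL_2$ (Shimura [Sh], Rohrlich [R1]), for $GL_3$ (Luo [Lu]) and for $GL_4$ (Radziwiłł and Yang [RY]). Dimitrov, Januszewski and Raghuram [DJR] treat certain symplectic $L$-functions of any degree, but they need a critical point other than the centre, which an elliptic curve does not have. For a single Hilbert modular form, Rohrlich [R2] finds non-vanishing twists by ray class characters of $F$, which need not come from $\mathbb Q$.

Kriz and Nordentoft [KN] study twists of $p$-power order over $\mathbb Q$ and relate their non-vanishing to a conjecture of Kurihara [Ku]. For real quadratic fields, Loeffler and Zerbes [LZ, §14] obtain horizontal non-vanishing, also modulo $p$, under hypotheses that include an equality between a Selmer rank and a $p$-adic order of vanishing. For imaginary quadratic fields, where the symbols are still one-dimensional, see Namikawa [Na].

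In Section 1 we recall the closed symbols and use them, over a CM extension $K$ of $F$, to attach to each $\chi$ a power series $A_\chi$ in the anticyclotomic variables. Its constant term is essentially $L(E/K,\chi,1)$. In Section 2 we state the theorems of Wan, Hung and Nekovář on which we rely. For a cyclic extension $L/\mathbb Q$ of degree $p^m$, Wan's theorem over $FL$ bounds the product of all the $A_\chi$ by a Selmer group. In Section 3 we construct fields $L$ for which the non-trivial characters contribute very little to that Selmer group. In Section 4 we deduce that the product vanishes to an order bounded independently of $m$. A character of large order has too many Galois conjugates for its factor to vanish at all.

Several ideas are borrowed. Burungale, Castella and Skinner [BCS] apply Wan's theorem after base change and avoid comparing periods; see also [LX]. Changing Selmer groups by auxiliary primes is the method of Mazur and Rubin [MR]. The pairing in Subsection 3.3 is a residual form of the Mazur–Tate height [MT], and controlling such a pairing by Frobenius elements is in the spirit of Smith [Sm].

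Two natural questions remain open. We obtain non-vanishing in a cyclotomic $\mathbb Z_p$-tower only after a tame twist (Corollary 4.4). We also do not produce a twisted $L$-value that is exactly a $p$-adic unit.

## 1. Closed Hilbert modular symbols

In this section we fix notation and recall the relation between modular symbols and $L$-values.

### 1.1. Admissible primes

Let $F$ be a totally real field of even degree $d$, with discriminant $D_F$, class number $h_F$ and Galois closure $\tilde F$. Let $E/F$ be an elliptic curve of conductor $\mathfrak n$ without complex multiplication. Except in Section 3, we assume that $E$ is modular.

**Definition 1.1.** A prime $p$ is *admissible* for $E/F$ if:

* (A1) $p>8d$, $p\nmid D_Fh_F$, and at each $\mathfrak p\mid p$ the curve has good reduction with $a_{\mathfrak p}\not\equiv0,1 \pmod p$;
* (A2) the image of $G_{\tilde F}$ in $\operatorname{Aut}E[p]$ contains $SL_2(\mathbb F_p)$;
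* (A3) for each $v\mid\mathfrak n$ we have $Nv\not\equiv\pm1\pmod p$, and $p\nmid\operatorname{ord}_v(j_E)$ if $\operatorname{ord}_v(j_E)<0$.

Condition (A3) implies that $E(F_v)[p]=0$ for $v\mid \mathfrak n$, and that $E[p]$ has conductor $\mathfrak n$ away from $p$. By Serre's theorems [S1, S2], the primes that split completely in $F$ are admissible outside a set of density zero.

Fix an admissible $p$, an isomorphism $\mathbb C\cong\overline{\mathbb Q}_p$, and the valuation with $\operatorname{val}(p)=1$. Let $\alpha_{\mathfrak p}$ be the unit root of Frobenius at $\mathfrak p\mid p$.

Choose a prime $q\equiv-1 \pmod{8pD_FN\mathfrak n}$ and put $K=F(\sqrt{-q})$. All primes of $F$ dividing $p\mathfrak nD_F$ split in $K$. Let $\eta$ be the character of $\mathbb Q(\sqrt{-q})$. Let $K_\infty$ be the anticyclotomic $\mathbb Z_p^d$-extension of $K$, and put
$$\Gamma=\operatorname{Gal}(K_\infty/K),\qquad\Lambda=\mathbb Z_p[[\Gamma]]\cong\mathbb Z_p[[X_1,\dots,X_d]].$$

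### 1.2. The symbols and their pairing with a cusp form

Let $k$ be $F$ or $K$, and let $\mathfrak d$ be its different. Put
$$Y_k=PGL_2(k)\backslash PGL_2(\mathbb A_k)/C_\infty U_0(\mathfrak n),$$
where $C_\infty$ is a maximal connected compact subgroup at infinity.

For $k=F$, let $f$ be the normalized newform of $E$ and put $\omega_f=(2\pi i)^df\,dz_1\wedge\dots\wedge dz_d$. The group $\{\pm1\}^d$ acts on $Y_F$ by partial reflections. For a vector of signs $\epsilon$, viewed as a character of this group, put $\omega^\epsilon=\sum_\iota\epsilon(\iota)\iota^*\omega_f$. For $k=K$, the base change of $f$ gives a rapidly decreasing harmonic $d$-form on $Y_K$ (see [Hi]).

Write $\omega$ for either form. Its class spans a Hecke eigenline in $H^d_c(Y_k,\mathbb C)$, of sign $\epsilon$ if $k=F$, and this line is defined over $\mathbb Q$. Hence the integrals of $\omega$ over all $d$-cycles relative to the cusps span a module $\mathbb Z_{(p)}\Omega$. This is the *period lattice*. For $k=F$ we write $\Omega=\Omega^\epsilon$ and call it the canonical period.

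**Definition 1.2.** Let $\mathfrak f=\prod v^{n_v}$ be prime to $\mathfrak{nd}$. Let $g_{\mathfrak f}$ have component $\begin{pmatrix}\varpi_v^{n_v}&1\\0&1\end{pmatrix}$ at $v\mid\mathfrak f$ and component $1$ elsewhere. The map $y\mapsto\operatorname{diag}(y,1)g_{\mathfrak f}$ induces a proper map to $Y_k$ from a union of copies of $\mathbb R\times(S^1)^{d-1}$ indexed by the narrow ray class group $Cl_{\mathfrak f}$. The resulting cycles $C_a$, $a\in Cl_{\mathfrak f}$, are the *closed symbols* of conductor $\mathfrak f$. Put
$$\theta_{\mathfrak f}=\sum_a\Big(\frac1\Omega\int_{C_a}\omega\Big)[a]\in\mathbb Z_{(p)}[Cl_{\mathfrak f}].$$

For a real quadratic field, $C_a$ is the diangle $\{x,\infty;x',gx'\}$ of [Ho], where $g$ is an element of the modular group fixing the cusps $x$ and $\infty$.

**Lemma 1.3** (Birch's formula [M2, Ha, Hi]). *Let $\psi$ be a character of $Cl_{\mathfrak f}$, of sign $\epsilon$ if $k=F$. Then*
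$$\psi(\theta_{\mathfrak f})=c_k\,\psi(\mathfrak d)^{-1}\frac{L(E/k,\psi,1)}{\Omega}\prod_{v\mid\mathfrak f}e_v .$$
*Here $c_k\ne0$ is a constant, and $c_F$ is a product of powers of $2$, $i$ and $\sqrt{D_F}$. If $\psi_v$ has conductor $v^{n_v}$, then $e_v$ is its Gauss sum. If $n_v=1$ and $\psi_v$ is unramified, then $e_v=a_v-\psi(v)-\psi(v)^{-1}$.*

To fix normalizations, let $\mathbf e_v$ be the standard additive character and $W_v$ the Whittaker newvector. The local integral at $v\mid\mathfrak f$ is
$$\int \mathbf e_v(y)W_v(\operatorname{diag}(y\varpi_v^{n_v},1))\psi_v(y)\,d^\times y,$$
where $1+v^{n_v}$ has volume one. The Gauss sum is $\sum_u(\psi_v\mathbf e_v)(u\varpi_v^{-n_v})$, taken over the units modulo $v^{n_v}$.

In particular, $L(E/F,\psi,1)/\Omega^\epsilon$ is $p$-integral when the conductor of $\psi$ is prime to $p\mathfrak{nd}$.

### 1.3. $p$-adic interpolation

We recall the construction of Manin and Haran [M2, Ha]. The ordinary $p$-stabilization of $\omega$ is a $\mathbb Z_p$-linear combination of pull-backs of $\omega$ to level $p\mathfrak n$. Form the elements $\theta_{\mathfrak fp^n}$ with this stabilization, for $\mathfrak f$ prime to $p$, and multiply them by $\prod_{w\mid p}\alpha_w^{-n}$. They are compatible as $n\geq1$ varies, and define an element of $\mathbb Z_p[[Cl_{\mathfrak fp^\infty}]]$.

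The values of this element are given by Lemma 1.3 with one more factor $e_w$ for each $w\mid p$. If $\psi_w$ has conductor $w^n$ with $n>0$, then $e_w$ is $\alpha_w^{-n}$ times the Gauss sum. If $\psi_w$ is unramified, then
$$e_w=(1-\psi(w)/\alpha_w)(1-\psi(w)^{-1}/\alpha_w).$$
By (A1) this last factor is a unit when $\psi$ has $p$-power order.

**Definition 1.4.** An *auxiliary field* is a cyclic extension $L/\mathbb Q$ of degree $p^m>1$ such that each ramified prime is totally ramified in $L$, is prime to $pN\mathfrak n$, and splits completely in $K$. We write $S$ for the set of ramified primes, $G=\operatorname{Gal}(L/\mathbb Q)$, and $t=\gamma-1$ for a generator $\gamma$ of $G$.

Such a field is totally real, and $\operatorname{Gal}(K_\infty L/K)=\Gamma\times G$. Take $k=K$. The construction above gives $A_1\in\Lambda$ for $\mathfrak f=1$, and $A^L\in\Lambda[G]$ for $\mathfrak f=\prod_{\ell\in S}\ell$. For a character $\chi\ne1$ of $G$ put $A_\chi=\chi(A^L)$. At the trivial character of $G$, Lemma 1.3 gives
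$$\mathbf 1(A^L)=A_1\prod_{w\mid S}\big(a_w-\operatorname{Frob}_w-\operatorname{Frob}_w^{-1}\big).\tag{1}$$

Let $\nu$ be a character of $\Gamma$ of finite order and conductor $\prod\mathfrak p^{n_{\mathfrak p}}$. Its components at the two primes above $\mathfrak p$ are inverse to each other. Multiplying the Gauss sums in pairs, we obtain for every $\chi$, including $\chi=1$,
$$\nu(A_\chi)=g_\chi\,u(\chi\nu)\prod_{\mathfrak p\mid p}\Big(\frac{N\mathfrak p}{\alpha_{\mathfrak p}^2\chi(\mathfrak p)^2}\Big)^{n_{\mathfrak p}}\frac{L(E/K,\chi\nu,1)}{\Omega_K}.\tag{2}$$
Here $\Omega_K=\Omega/c_K$ does not depend on $L$, and $g_\chi$ is a $p$-adic unit independent of $\nu$. The unit $u(\chi\nu)$ is the product of the $e_w$ over those $w\mid p$ at which $\nu$ is unramified.

## 2. Selmer groups in the anticyclotomic tower

### 2.1. Definition and control

Let $S$ be a finite set of primes different from $p$. Let $K_\Sigma$ be the maximal extension of $K$ unramified outside $p\mathfrak n$ and $S$. For a Galois pro-$p$ extension $M/K$ inside $K_\Sigma$, put
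$$\operatorname{Sel}^S(M)=\ker\Big(H^1(K_\Sigma/M,E[p^\infty])\to\prod_{w\mid p}H^1(M_w,\tilde E_w[p^\infty])\Big),$$
where $\tilde E_w$ is the reduction of $E$. Let $X^S(M)$ be the Pontryagin dual. We omit $S$ when it is empty.

By (A1) and (A2), the modules $E[p]$ and $\tilde E_w[p]$ have no invariants over pro-$p$ extensions. So for $M\subset M'$, inflation and restriction give
$$\operatorname{Sel}^S(M)=\operatorname{Sel}^S(M')^{\operatorname{Gal}(M'/M)}.\tag{3}$$
Similarly, the condition at $w\mid p$ may be tested on inertia. By (A3), the local cohomology at the primes above $\mathfrak n$ vanishes.

### 2.2. Three theorems from Iwasawa theory

**Theorem 2.1** (Wan [Wa, Theorems 3 and 82]). *Let $E$ be a modular elliptic curve of conductor $\mathfrak n'$ over a totally real field $F'$ of even degree. Let $p\ge7$ be unramified in $F'$. Assume that $E$ has good ordinary reduction above $p$, that the image of $G_{F'}$ on $E[p]$ contains $SL_2(\mathbb F_p)$, and that (A3) holds. Let $K'/F'$ be a CM extension, ramified at some finite prime, in which all primes dividing $p\mathfrak n'D_{F'}$ split. Let $\mathbf K'$ be the compositum of its cyclotomic and anticyclotomic towers.*

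*Then, after inverting $p$, the $p$-adic $L$-function $\mathcal L$ of $E/K'$ divides the characteristic ideal of the dual ordinary Selmer group of $E$ over $\mathbf K'$. Up to a non-zero constant and a unit of the Iwasawa algebra, the value of $\mathcal L$ at a finite order anticyclotomic character $\nu$ of conductor $\prod\mathfrak p^{n_{\mathfrak p}}$, with all $n_{\mathfrak p}>0$, is*
$$\prod_{\mathfrak p\mid p}(N\mathfrak p/\alpha_{\mathfrak p}^2)^{n_{\mathfrak p}}\,L(E/K',\nu,1).$$

The characteristic ideal of a non-torsion module is taken to be zero. Wan works with a Hida family; for the passage to weight two see [BCS, §3.2]. The technical conditions of his paper are listed as (H1)–(H3) in [BCS, §3.1]. Here (H1) follows from the large image. By (A3), the curve $E$ is itself a minimal modular lift, which is (H2), and no bad prime has norm $-1$ modulo $p$, which gives (H3).

Let $B$ be the quaternion algebra over $F$ ramified exactly at the infinite places. Let $\phi$ be the primitive $\mathbb Z$-valued eigenfunction corresponding to $f$ on the finite set $B^\times\backslash\widehat B^\times/\widehat F^\times U_0(\mathfrak n)$. Put
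$$\langle\phi,\phi\rangle=\sum_x\frac{\phi(x)^2}{w_x},\qquad\Omega^{\rm Gr}=\frac{(8\pi^2)^d\,(f,f)}{\langle\phi,\phi\rangle}.$$
Here $w_x$ is the order of the stabilizer of $x$, and $(f,f)=\int_{Y_F}|f|^2\,dx\,dy$.

**Theorem 2.2** (Hung [Hu, Theorems A and B], following Vatsal [Va] and Cornut–Vatsal [CV]). *Let $\xi$ be a character of $F$ of order at most two, trivial at the primes above $p$, whose conductor is prime to $\mathfrak n$ and split in $K$. Fix $\mathfrak p\mid p$. As $\nu$ runs over the finite order characters of $\Gamma$ of conductor $\mathfrak p^n$, $n\ge0$, we have*
$$\inf_\nu\operatorname{val}\big(N\mathfrak p^{\,n}L(E/K,\xi\nu,1)/\Omega^{\rm Gr}\big)=0.$$

This is the vanishing of the $\mu$-invariant of the theta element built from $\phi$. The period is normalized as in the explicit Waldspurger formula [CST], whose remaining constants are prime to $p$ by (A1).

**Theorem 2.3** (Nekovář [Ne, Theorem A]). *If $\nu$ is a finite order character of $\Gamma$ with $L(E/K,\nu,1)\ne0$, then $H^1_f(K,V_pE\otimes\nu^{\pm1})=0$.*

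Nekovář's hypothesis on the Galois image holds here, because $G_K$ maps onto $GL_2(\mathbb Z_p)$.

For good ordinary reduction, the local conditions of Subsection 2.1 agree with those of Bloch and Kato up to finite groups [Gr, §2]. By (3) and Theorems 2.2 and 2.3, the specialization of $X(K_\infty)$ at some $\nu$ is finite. We may therefore fix
$$0\neq Q_0\in\operatorname{Fitt}_\Lambda X(K_\infty).$$
This element does not depend on any auxiliary field.

**Corollary 2.4.** *Let $L$ be an auxiliary field. After extending scalars to a sufficiently large $p$-adic field, $\prod_{\chi\in\hat G}A_\chi$ divides every element of $\operatorname{Fitt}_\Lambda X^S(K_\infty L)$.*

*Proof.* Theorem 2.1 applies to $F'=FL$ and $K'=KL$. Indeed, $E$ is modular over $F'$ by cyclic base change. The large image and (A3) persist in a cyclic $p$-extension unramified at $\mathfrak n$. The newly ramified primes lie above $S$ and split in $K'$.

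The group $\operatorname{Sel}^S(\mathbf K')$ contains the ordinary Selmer group. So the Fitting ideal of its dual lies in the characteristic ideal of Theorem 2.1, and is divisible by $\mathcal L$. Fitting ideals commute with base change. By (3), the image of $\mathcal L$ under $\operatorname{Gal}(\mathbf K'/K')\to\Gamma$ therefore divides $\operatorname{Fitt}_\Lambda X^S(K_\infty L)$.

We compare this image with $\prod A_\chi$ at characters $\nu$ ramified at every prime above $p$. We have
$$L(E/K',\nu,1)=\prod_\chi L(E/K,\chi\nu,1),\qquad\prod_\chi\chi(\mathfrak p)=1,\qquad\prod_{\mathfrak p'\mid\mathfrak p}\frac{N\mathfrak p'}{\alpha_{\mathfrak p'}^2}=\Big(\frac{N\mathfrak p}{\alpha_{\mathfrak p}^2}\Big)^{p^m}.$$
These characters are Zariski dense, since each inertia group in $\Gamma$ above $p$ is infinite. By (2), the two elements differ by a non-zero constant and a unit. $\square$

## 3. Construction of auxiliary fields

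This section uses only Galois cohomology.

**Definition 3.1.** An auxiliary field $L$ is *good* for $E/K$ if $t^3$ annihilates $\operatorname{Sel}^S(KL)[p]$. It is *very good* if, in addition, $a_w\not\equiv2\pmod p$ for all primes $w$ of $K$ above $S$.

The section is devoted to the proof of the following theorem.

**Theorem 3.2.** *Let $p>8dr$ be admissible for elliptic curves $E_1,\dots,E_r$ over $F$, and choose $q$ as in Subsection 1.1 for all of them. For every $m\ge1$ there are infinitely many auxiliary fields of degree $p^m$ that are good for every $E_i/K$. If $r=1$ and $\operatorname{Ind}_F^{\mathbb Q}E_1[p]$ is absolutely irreducible, they can be chosen very good.*

We call the situation of the last sentence the *irreducible case*. Fix $m$ and a finite set $\Sigma_0$ of primes containing the divisors of $pqD_F\prod N\mathfrak n_i$. It suffices to find one field of the required kind that is unramified at $\Sigma_0$.

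### 3.1. The Galois module

Put $W=\bigoplus_i\operatorname{Ind}_K^{\mathbb Q}E_i[p]$, so that $p>2\dim W$. The Weil pairing identifies $W$ with $W^*=\operatorname{Hom}(W,\mu_p)$. For a direct summand $U$ of $W$, let $U^+$ be the smallest $G_{\mathbb Q_p}$-submodule with unramified quotient $U^-$. By (A1), $H^0(\mathbb Q_p,U^-)=0$.

Put $\tilde K=\tilde FK$, and let $\mathcal N$ be the absolute Galois group of $\tilde K(W,\mu_{p^\infty})$.

**Lemma 3.3.**

(i) *$W$ is semisimple. For each irreducible summand $U$, both $U^+$ and the subspace fixed by complex conjugation have dimension $\frac12\dim U$.*

(ii) *Some $\tau\in G_{\tilde K(\mu_{p^\infty})}$ acts on $W$ as $-1$.*

(iii) *If $U$ is an irreducible summand, every non-zero $x\in H^1(\mathbb Q,U)$ restricts to a surjection $\mathcal N\to U$.*

(iv) *The Kummer characters $\kappa_v:\mathcal N\to\mu_p$ of the prime numbers $v$ are linearly independent.*

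*Proof.* As a $G_{\tilde F}$-module, $W$ is a sum of conjugates of the $E_i[p]$ and of their twists by $\eta$. These are irreducible, odd and ordinary. The group $G_{\tilde F}$ has index prime to $p$, and contains complex conjugation and the inertia groups at $p$. This proves (i).

Since $SL_2(\mathbb F_p)$ is perfect, $G_{\tilde K(\mu_{p^\infty})}$ acts on each conjugate through all of $SL_2(\mathbb F_p)$. Its projective image is a subdirect product of copies of the simple group $PSL_2(\mathbb F_p)$. Hence it is a power of that group, and each projection factors through one coordinate. Take an element all of whose coordinates have order two. The square of a lift is the required $\tau$.

The element $\tau$ is central in $G_{\mathbb Q}/\mathcal N$, so $H^1(G_{\mathbb Q}/\mathcal N,U)=0$. Thus $x|_{\mathcal N}$ is a non-zero equivariant homomorphism, and (iii) follows.

The same description applies to the image of $G_{\tilde K(\mu_p)}$. It shows that $\operatorname{Gal}(\tilde K(W)/\mathbb Q)$ has no composition factor of order $p$. So $\tilde K(W,\mu_{p^\infty})$ contains no cyclic extension of $\mathbb Q(\mu_{p^\infty})$ of degree $p$, which gives (iv). $\square$

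Call a prime $\ell\notin\Sigma_0$ *positive* or *negative* if it splits completely in $\tilde K(\mu_{p^m})$ and its Frobenius acts on $W$ as $+1$ or $-1$, respectively. At a negative prime all local cohomology of $W$ vanishes.

**Lemma 3.4.** *Let $b,b'$ be bilinear forms on a product of two finite $\mathbb F_p$-vector spaces, with $\operatorname{rank}b'<p$. Suppose that $b'(x,y)\neq0$ for some $x$ in the left kernel and some $y$ in the right kernel of $b$. Then $\operatorname{rank}(b+nb')>\operatorname{rank}b$ for some $n\in\mathbb F_p^\times$.*

*Proof.* Choose bases in which $b$ is an identity block of size $k$ bordered by zeros, and in which $x$ and $y$ are the basis vectors of index $k+1$. The leading minor of $b+nb'$ of size $k+1$ is a polynomial in $n$ of degree less than $p$. Its constant term is zero and its linear coefficient is $b'(x,y)$. $\square$

### 3.2. Positive primes

Let $T$ be a finite set of positive primes. For each $\ell\in T$ choose a line $\mathcal H_\ell$ in the plane $\operatorname{Hom}(G_{\mathbb Q_\ell},\mathbb F_p)$, different from the unramified line. For a summand $U$ of $W$, let $\mathcal S(U)\subset H^1(\mathbb Q,U)$ consist of the classes that

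* have trivial image in $H^1(\mathbb Q_p,U^-)$,
* lie in $\mathcal H_\ell\otimes U$ at each $\ell\in T$,
* are unramified at all other primes.

The local conditions for $U$ and $U^*$ are orthogonal complements. The condition at $p$ is $H^1(\mathbb Q_p,U^+)$, of dimension $\dim U^+$, and $H^0(\mathbb Q_p,U)=0$. At any other prime $v$ the condition has the same dimension as $H^0(\mathbb Q_v,U)$. The Greenberg–Wiles formula [DDT, §2.3] and Lemma 3.3(i) give
$$\dim\mathcal S(U)=\dim\mathcal S(U^*).\tag{4}$$

**Lemma 3.5.** *Choose $T$ and the lines $\mathcal H_\ell$ so that $\dim\mathcal S(W)$ is minimal. Then $\langle x(\sigma),y(\sigma)\rangle=0$ for all $x,y\in\mathcal S(W)$ and all $\sigma\in\mathcal N$.*

*Proof.* Suppose not. By Chebotarev's theorem there is a positive prime $\ell\notin T$ at whose Frobenius $x$ and $y$ take the values $x(\sigma)$ and $y(\sigma)$.

Evaluation at a Frobenius element and at a generator of tame inertia identifies $H^1(\mathbb Q_\ell,W)$ with the pairs $(a,b)\in W\oplus W$. The local Tate pairing is a non-zero multiple of $\langle a,b'\rangle-\langle b,a'\rangle$. Let $V\subset W\oplus W$ be the image of the Selmer group with no condition at $\ell$. By global duality $V$ is isotropic.

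Consider on $V\times W$ the two forms
$$((a,b),u)\mapsto\langle b,u\rangle,\qquad((a,b),u)\mapsto\langle a,u\rangle.$$
The vector $(x(\sigma),0)$ is in the left kernel of the first. The vector $y(\sigma)$ is in its right kernel, because $(y(\sigma),0)\in V$ and $V$ is isotropic. The second form is non-zero on this pair.

By Lemma 3.4, for some $n\neq0$ the subspace $b+na=0$ meets $V$ in a smaller space than the unramified subspace $b=0$ does. The subspace $b+na=0$ has the form $\mathcal H_\ell\otimes W$ for a ramified line. Adding $\ell$ to $T$ with this line lowers $\dim\mathcal S(W)$, a contradiction. $\square$

In the irreducible case we take $T=\emptyset$. Otherwise we fix $T$ and the lines as in Lemma 3.5.

### 3.3. Negative primes and a pairing

Identify the groups $\mu_p$ and $\frac1p\mathbb Z/\mathbb Z$ with $\mathbb F_p$. Let $\ell$ be a positive or negative prime, with a chosen prime of $\overline{\mathbb Q}$ above it. Let $\lambda_\ell:G_{\mathbb Q}\to\mathbb F_p$ be the character of conductor $\ell$ normalized by
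$$\operatorname{inv}_\ell(\lambda_\ell\cup z)=z(\operatorname{Frob}_\ell)\quad\text{for unramified }z\in H^1(\mathbb Q_\ell,\mu_p).$$
The reciprocity law gives, with a universal sign,
$$\lambda_\ell(\operatorname{Frob}_v)=\pm\kappa_v(\operatorname{Frob}_\ell)\qquad(v\neq\ell).\tag{5}$$

Call a character $\lambda\ne0$ *suitable* if it is a finite sum
$$\lambda=\sum_{\ell\in T}\lambda_\ell+\sum_{\ell\text{ negative}}n_\ell\lambda_\ell$$
that vanishes on $G_{\mathbb Q_v}$ for each $v\in\Sigma_0$ and spans $\mathcal H_\ell$ locally at each $\ell\in T$.

Suitable characters exist. By Lemma 3.3(ii),(iv), formula (5) and Chebotarev's theorem, there is a negative prime $\ell_0$ for which $\lambda_{\ell_0}(\operatorname{Frob}_v)$ takes any prescribed values at the primes $v\in\Sigma_0\cup T$.

Write $W$ as a direct sum of irreducible modules $U$. Choose cocycles representing bases of $\mathcal S(U)$ and $\mathcal S(U^*)$, and use their linear combinations to represent all classes.

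For $x\in\mathcal S(U)$ and $y\in\mathcal S(U^*)$, the class $x\cup y$ is everywhere locally trivial. Since $\mathbb Q$ has class number one, there is a $\mu_p$-valued cochain $c$ on $G_{\mathbb Q,\Sigma_0\cup T}$ with $dc=x\cup y$. We choose $c$ for pairs of basis vectors and extend bilinearly.

Let $\lambda$ be suitable. On $G_{\mathbb Q_\ell}$ we can write $x=\lambda u_\ell$ if $\ell\in T$, and $x=du_\ell$ if $\ell$ is negative. In both cases $u_\ell\in U$ is unique.

**Definition 3.6.** Define a bilinear form on $\mathcal S(U)\times\mathcal S(U^*)$ by
$$\beta_\lambda(x,y)=\sum_{\ell\in T}\operatorname{inv}_\ell\Big(\tbinom{\lambda}{2}u_\ell\cup y-\lambda\cup c\Big)+\sum_{\ell\text{ negative}}\operatorname{inv}_\ell\big(\lambda\cup(u_\ell\cup y-c)\big).$$

The expressions in parentheses are cocycles; for the first, use $d\binom\lambda2=-\lambda\cup\lambda$. At a negative prime the cocycle $u_\ell\cup y-c$ is unramified, and $u_\ell=-\frac12x(\operatorname{Frob}_\ell)$. So that prime contributes
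$$n_\ell\Big(-\tfrac12\langle x(g),y(g)\rangle-c(g)\Big),\qquad g=\operatorname{Frob}_\ell.\tag{6}$$

**Lemma 3.7.** *There is a suitable $\lambda$ for which $\beta_\lambda$ is non-degenerate for every $U$.*

*Proof.* Choose $\lambda$ so that the direct sum of the forms $\beta_\lambda$ over all $U$ has maximal rank. We first compute how this form can be varied.

Let $\sigma,\sigma'\in\mathcal N$ and define $h$ by $\sigma\sigma'=h\sigma'\sigma$. All the cocycles $x$, $y$ and $\kappa_v$ vanish at the commutator $h$. The identity $dc=x\cup y$ gives
$$c(\tau h)=c(\tau)+c(h),\qquad c(h)=\langle x(\sigma'),y(\sigma)\rangle-\langle x(\sigma),y(\sigma')\rangle.$$

Take a finite Galois extension of $\mathbb Q$ containing $\tilde K(W,\mu_{p^m})$, through which all the $x$, $y$, $c$ and the $\kappa_v$ for $v\in\Sigma_0\cup T$ factor. Choose new negative primes $\ell_1,\ell_2$ whose Frobenius elements in this extension are $\tau$ and $\tau h$. By (5), the character $\lambda'=\lambda_{\ell_2}-\lambda_{\ell_1}$ is locally trivial at $\Sigma_0\cup T$. Hence $\lambda+n\lambda'$ is suitable for every $n$, and (6) gives
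$$\beta_{\lambda+n\lambda'}(x,y)=\beta_\lambda(x,y)+n\big(\langle x(\sigma),y(\sigma')\rangle-\langle x(\sigma'),y(\sigma)\rangle\big).$$
The coefficient of $n$, summed over all $U$, has rank at most $2\dim W<p$.

Suppose that $\beta_\lambda$ is degenerate for some $U$. By (4) it has a left kernel vector $x\neq0$ and a right kernel vector $y\neq0$. Maximality and Lemma 3.4 force
$$\langle x(\sigma),y(\sigma')\rangle=\langle x(\sigma'),y(\sigma)\rangle\qquad\text{for all }\sigma,\sigma'\in\mathcal N.$$
This symmetric form on $\mathcal N$ is non-zero by Lemma 3.3(iii). Since $p$ is odd, it is non-zero somewhere on the diagonal. This contradicts Lemma 3.5.

In the irreducible case we argue instead as follows. The two sides of the last identity show that the form factors through $x$ in each variable. It therefore defines a non-zero symmetric equivariant pairing $U\times U\to\mu_p$. But $U$ is $\operatorname{Ind}_F^{\mathbb Q}E_1[p]$ or its twist by $\eta$. It is absolutely irreducible and carries a perfect alternating pairing with values in $\mu_p$, so Schur's lemma excludes a symmetric one. $\square$

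### 3.4. Proof of Theorem 3.2

Take $\lambda$ as in Lemma 3.7, and let $S$ be its set of ramified primes. Each $\ell\in S$ is congruent to $1$ modulo $p^m$, so the $\ell$-component of $\lambda$ lifts to a surjection $(\mathbb Z/\ell)^\times\to\mathbb Z/p^m$. The sum of these lifts cuts out an auxiliary field $L$. Let $\gamma$ correspond to $1\in\mathbb Z/p^m$.

Put $N=p^m$ and $R=\mathbb F_p[G]=\mathbb F_p[t]/(t^N)$. By Shapiro's lemma, the sum of the groups $\operatorname{Sel}^S(KL)[p]$ for the curves $E_i$ is a submodule $\mathcal M\subset H^1(\mathbb Q,W\otimes R)$. It consists of the classes that are unramified outside $S\cup\{p\}$ and vanish in $H^1(\mathbb Q_p,W^-\otimes R)$.

For $\ell\in T$ we have $H^1(\mathbb Q_\ell,W\otimes R)=W\otimes H^1(L_\ell,\mathbb F_p)$. The second factor has dimension two, so it is killed by $t^2$. It is therefore enough to show that $t$ kills the submodule $\mathcal M_0$ of classes that are locally trivial at $T$.

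Suppose it does not. Then some element of $\mathcal M_0$ is killed by $t^2$ but not by $t$, and we may assume that it belongs to a single summand $U$. Since $H^0(\mathbb Q,U)=0$, it is represented by a cocycle $t^{N-2}(x+tx_1)$. Here $x$ is a cocycle with non-zero class, and
$$dx_1=-\lambda\cup x.$$

At $\ell\in T$ this cocycle is the coboundary of some $u\in U\otimes R$. Inertia at $\ell$ maps onto $G$, so $tu$ is divisible by $t^{N-2}$. Thus $u=t^{N-3}(u_0+tu_1+t^2u_2)$. Expanding $((1+t)^\lambda-1)u$, we find
$$x=\lambda u_0,\qquad x_1=\tbinom\lambda2u_0+\lambda u_1\qquad\text{on }G_{\mathbb Q_\ell}.\tag{7}$$

The local conditions outside $S$ descend from $U\otimes R$ to $U\otimes t^{N-2}R$. Away from $p$ this is because inertia acts trivially on $R$, and at $p$ it is because $H^0(\mathbb Q_p,U^-)=0$. Hence $x\in\mathcal S(U)$, and we may assume that $x$ is the chosen representative of its class.

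Let $y\in\mathcal S(U^*)$. The cochain $x_1\cup y-\lambda\cup c$ is a global $2$-cocycle with values in $\mu_p$. We compute its local invariants.

* Outside $\Sigma_0\cup S$ it is unramified, so the invariant is zero.
* At $v\in\Sigma_0$ the character $\lambda$ vanishes. Then $x_1$ is a cocycle satisfying the local condition, so it is orthogonal to $y$ and the invariant is zero.
* At a negative prime $\ell$, the cocycle $x_1-\lambda\cup u_\ell$ is a coboundary. We obtain the corresponding term of Definition 3.6.
* At $\ell\in T$ we use (7). The term $\lambda u_1\cup y$ is a multiple of $\lambda\cup\lambda$, which is a coboundary. Again we obtain the term of Definition 3.6.

The invariants sum to zero. So $\beta_\lambda(x,y)=0$ for every $y$, which contradicts Lemma 3.7. Thus $L$ is good.

In the irreducible case every prime of $S$ is negative. Then $a_w\equiv-2\pmod p$ for $w\mid S$, and $L$ is very good. $\square$

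## 4. Non-vanishing theorems

### 4.1. Estimates for the power series $A_\chi$

Let $P\ne0$ be a power series in $X_1,\dots,X_d$ with bounded coefficients in a discretely valued $p$-adic field. Let $\mu(P)$ be the least valuation of a coefficient. Let $P_{\rm low}$ be the non-zero homogeneous part of lowest degree, and put
$$\operatorname{ord}P=\deg P_{\rm low},\qquad e(P)=\mu(P_{\rm low})-\mu(P).$$
By Gauss's lemma, $\operatorname{ord}$ and $e$ are additive in products. Both are non-negative and both vanish on constants. For this reason we never need to compare periods over $F$ with periods over $FL$.

Write $\varphi$ for Euler's function, and put $s=\dim\operatorname{Sel}(K)[p]$.

**Proposition 4.1.** *Let $L$ be good of degree $p^m$, and let $\chi$ be a character of $G$ of order $p^j>1$. Then*
$$\varphi(p^j)\operatorname{ord}A_\chi\le\operatorname{ord}Q_0.$$
*If $L$ is very good, then also*
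$$\varphi(p^j)\,e(A_\chi)\le e(Q_0)+3sm.$$

*Proof.* Put $X'=X^S(K_\infty L)$ and $\mathrm{Nm}=\sum_{g\in G}g$. By (3) there is an exact sequence
$$X'/\mathrm{Nm}\,X'\xrightarrow{\ t\ }X'\to X^S(K_\infty)\to0.\tag{8}$$
We find an element of the Fitting ideal of each outer term.

The kernel of $X^S(K_\infty)\to X(K_\infty)$ is a quotient of the sum, over $w\mid S$, of the duals of
$$H^1\big(I_w,\operatorname{Hom}(\Lambda,E[p^\infty])\big)^{\operatorname{Frob}_w}.$$
Each dual has a $2\times2$ presentation over $\Lambda$. The constant term of its determinant is a unit times $1-a_w+Nw$, which is non-zero. Let $Q_S$ be the product of these determinants. Then $Q_0Q_S\in\operatorname{Fitt}X^S(K_\infty)$ and $\operatorname{ord}Q_S=0$. If $L$ is very good, $Q_S$ is a unit.

By (3), the $\Gamma$-coinvariants of $X'/\mathrm{Nm}\,X'$ are $Z=X^S(KL)/\mathrm{Nm}$. Since $L$ is good, $t^3Z\subset pZ$. Write $\mathrm{Nm}=\prod_{i=1}^m\Phi_i$, where
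$$\Phi_i=t^{\varphi(p^i)}+p\cdot(\text{unit})$$
is the $p^i$-th cyclotomic polynomial evaluated at $1+t$. On $Z_i=Z/\Phi_iZ$ we have
$$pZ_i=t^{\varphi(p^i)}Z_i\subset t\,pZ_i,$$
because $\varphi(p^i)\geq4$. Nakayama's lemma gives $pZ_i=0$.

The module $Z$ has a filtration whose graded pieces are quotients of the $Z_i$. So $Z$ is finite, of length at most $m\dim(Z/pZ)$. Choose $Q_1\in\operatorname{Fitt}(X'/\mathrm{Nm}\,X')$ with constant term $\#Z$. Then $\operatorname{ord}Q_1=0$.

If $L$ is very good, then $H^1(K_w,E[p])=0$ for $w\mid S$. The kernel of $t$ on $\operatorname{Sel}^S(KL)[p]$ is then $\operatorname{Sel}(K)[p]$. Hence $\dim(Z/pZ)\le3s$ and $e(Q_1)\le3sm$.

By (8), the product $Q_0Q_SQ_1$ lies in $\operatorname{Fitt}X'$. By Corollary 2.4 it is divisible by $\prod A_\chi$. The $\varphi(p^j)$ characters of order $p^j$ are conjugate over $\mathbb Q_p$, and $A^L\in\Lambda[G]$. So the corresponding factors all have the same invariants $\operatorname{ord}$ and $e$. Both inequalities follow from additivity. $\square$

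**Proposition 4.2.** *Suppose that very good fields of degree $p^m$ exist for all $m$. Then for each $\delta>0$ there is a character $\chi$ of such a field with*
$$\operatorname{val}\big(L(E/K,\chi,1)/\Omega_K\big)<\mu(A_1)+\delta.$$

*Proof.* Put $\mu_0=\mu(A_1)$, which is finite by Theorem 2.2. Let $L$ be very good of degree $p^m$, and write $A^L=\sum_{i<p^m}P_it^i$ with $P_i\in\Lambda$. The extra factors in (1) are units, so $\mu(P_0)=\mu_0$.

Let $\chi$ have order $p^j>1$. The $i$-th term of $A_\chi=\sum P_i(\chi(\gamma)-1)^i$ has $\mu$-invariant $\mu(P_i)+i/\varphi(p^j)$. If the minimum of these numbers is attained only once, then $\mu(A_\chi)\le\mu_0$.

Otherwise $-1/\varphi(p^j)$ is a slope of the Newton polygon of the points $(i,\mu(P_i))$. This polygon starts at height $\mu_0$ and its vertices have non-negative integer heights. So it has at most $\mu_0$ negative slopes.

Thus, for $m>\mu_0$, some $j$ with $m-\mu_0\le j\le m$ satisfies $\mu(A_\chi)\le\mu_0$. For large $m$, Proposition 4.1 gives $\operatorname{ord}A_\chi=0$ and
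$$\operatorname{val}A_\chi(0)=\mu(A_\chi)+e(A_\chi)\le\mu_0+\frac{e(Q_0)+3sm}{\varphi(p^{m-\mu_0})}.$$
The last term tends to zero as $m$ grows. Now apply (2) with $\nu=1$. $\square$

### 4.2. Twists by Dirichlet characters

In the next theorem the fields have arbitrary degree and modularity is not assumed. The $L$-functions are meromorphic by potential modularity.

**Theorem 4.3.** *For $i=1,\dots,r$, let $E_i$ be an elliptic curve without complex multiplication over a totally real field $F_i$. Let $\rho_i$ be a complex representation of the Galois group of a finite totally real extension of $F_i$. There is a set of primes $p$ of positive density with the following property. For every sufficiently large $m$, there are infinitely many Dirichlet characters $\chi$ of order $p^m$ and conductor prime to $p$ such that all the functions*
$$L(E_i/F_i,\rho_i\otimes\chi,s)$$
*are holomorphic and non-zero at $s=1$.*

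*Proof.* By potential modularity [BGGT, Theorem 5.4.1], there is a totally real Galois extension $M_i/F_i$ that splits $\rho_i$ and over which $E_i$ is modular. By Brauer's theorem, $\rho_i$ is an integer combination of representations induced from characters $\psi$ of solvable subgroups $H$ of $\operatorname{Gal}(M_i/F_i)$. By solvable descent, $E_i$ is modular over each $M_i^H$. It suffices to make the finitely many entire functions $L(E_i/M_i^H,\psi\chi,s)$ non-zero at $s=1$.

Let $F'$ be the field cut out by $\psi$, with $\sqrt2$ adjoined. It is totally real, has even degree, and is abelian over $M_i^H$. The function $L(E_i/F',\chi,s)$ is a product of entire functions, one of which is $L(E_i/M_i^H,\psi\chi,s)$. After enlarging the list, we may therefore assume that every $\rho_i$ is trivial, every $F_i$ has even degree, and every $E_i/F_i$ is modular.

Let $\tilde F$ be the Galois closure of the compositum of the $F_i$. Choose $p>8r[\tilde F:\mathbb Q]$ admissible for each $E_i$ over both $F_i$ and $\tilde F$. This holds for the primes that split completely in $\tilde F$, outside a set of density zero. Choose one $q$ for all these curves and fields, and put $K_i=F_i(\sqrt{-q})$ and $\tilde K=\tilde F(\sqrt{-q})$.

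For each $m$, Theorem 3.2 gives infinitely many fields $L$ of degree $p^m$ that are good for all $E_i/\tilde K$. Restriction embeds $\operatorname{Sel}^S(K_iL)$ in $\operatorname{Sel}^S(\tilde KL)$ compatibly with $G$, since $[\tilde K:K_i]$ is prime to $p$. So $L$ is good for each $E_i/K_i$.

Let $Q_{0,i}$ be the element $Q_0$ attached to $E_i/K_i$. Suppose that $\varphi(p^m)>\operatorname{ord}Q_{0,i}$ for all $i$, and let $\chi$ be a faithful character of $G$. Proposition 4.1 gives $\operatorname{ord}A_\chi=0$ for each curve. By (2),
$$L(E_i/F_i,\chi,1)\,L(E_i/F_i,\chi\eta,1)=L(E_i/K_i,\chi,1)\ne0.\qquad\square$$

**Corollary 4.4.** *Let $E$ be a modular elliptic curve without complex multiplication over a totally real field $F$. For $p$ in a set of positive density there is a Dirichlet character $\chi$ of conductor prime to $p$ such that $L(E/F,\chi\psi,1)\neq0$ for all but finitely many characters $\psi$ of the cyclotomic $\mathbb Z_p$-extension.*

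*Proof.* Replacing $F$ by $F(\sqrt2)$, we may assume that its degree is even. Take $p$ and $\chi$ from the proof of Theorem 4.3. Subsection 1.3 with $k=F$ gives a bounded power series in one variable that interpolates these $L$-values. Its constant term is non-zero, so it has finitely many zeros. $\square$

### 4.3. Closed symbols generate the period lattice

We first compare two normalizations of periods. The argument is the usual one with congruence numbers; compare [PW].

**Lemma 4.5.** *If $E$ is semistable, then $\operatorname{val}\big(\Omega^{\rm Gr}/\Omega^\epsilon\Omega^{-\epsilon}\big)\le0$ for every $\epsilon$.*

*Proof.* Let $\mathbb T$ be the $\mathbb Z_p$-algebra generated by the Hecke operators away from $\mathfrak n$ on cusp forms of parallel weight two, level $\mathfrak n$ and trivial character, localized at the maximal ideal $\mathfrak m$ of $E[p]$. Let $\pi_E:\mathbb T\to\mathbb Z_p$ be the eigenvalue map of $E$.

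All stabilizers that occur below have order prime to $p$, because $p\geq5$ is unramified in $F$. Since $E[p]$ is absolutely irreducible, the boundary cohomology of $Y_F$ vanishes at $\mathfrak m$ (see [NT, §4]). So the cup product is perfect on $H=H^d(Y_F,\mathbb Z_p)_{\mathfrak m}/\text{torsion}$, and it pairs the sign $\epsilon$ with the sign $-\epsilon$.

The class $h^\epsilon=[\omega^\epsilon]/\Omega^\epsilon$ is primitive in $H$. Up to powers of $2$ and $i$,
$$\Omega^\epsilon\Omega^{-\epsilon}\,(h^\epsilon\cup h^{-\epsilon})=(8\pi^2)^d(f,f).$$
We must therefore show that $h^\epsilon\cup h^{-\epsilon}$ divides $\langle\phi,\phi\rangle$.

Let $\mathcal F$ be the module of $\mathbb Z_p$-valued functions on the class set of $B$, localized at $\mathfrak m$. It is self-dual, and it is a faithful $\mathbb T$-module by the Jacquet–Langlands correspondence. Manning's theorem [Mn, Theorem 1.1] states that $(\mathcal F/p)[\mathfrak m]$ is one-dimensional under the following conditions, all of which hold by (A1)–(A3):

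* $p$ is unramified in $F$, and $E[p]$ is finite flat above $p$;
* $E[p]$ is absolutely irreducible over $F(\mu_p)$;
* the level $\mathfrak n$ is minimal, and none of its primes has norm $-1$ modulo $p$.

Hence $\mathcal F$ is free over $\mathbb T$ on one generator $\phi_0$. Write $\phi=a\phi_0$ with $a\in\mathbb T$. Then $\ker\pi_E$ annihilates $a$, and
$$\langle\phi,\phi\rangle=\pi_E(a)\langle\phi_0,\phi\rangle.$$

Choose $x\in H$ of sign $-\epsilon$ with $h^\epsilon\cup x=1$. The class $ax$ is an eigenclass for $\pi_E$, so $ax=b\,h^{-\epsilon}$ with $b\in\mathbb Z_p$. Thus $\pi_E(a)=b\,(h^\epsilon\cup h^{-\epsilon})$, which gives the divisibility. $\square$

**Theorem 4.6.** *Let $E$ be a semistable modular elliptic curve without complex multiplication over a totally real field $F$ of even degree. Let $p$ be admissible and let $\epsilon$ be any vector of signs.*

(i) *For each $\delta>0$ there is a ray class character $\psi$ of $F$, of sign $\epsilon$ and of conductor prime to $p\mathfrak nD_F$, such that*
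$$0\le\operatorname{val}\big(L(E/F,\psi,1)/\Omega^\epsilon\big)<\delta.$$

(ii) *The integrals of $\omega^\epsilon$ over the closed symbols of conductor prime to $p\mathfrak nD_F$ generate the period lattice $\mathbb Z_{(p)}\Omega^\epsilon$.*

*Proof.* We begin with a quadratic twist that fixes the sign and puts us in the irreducible case. Choose $b\in(\mathcal O_F/p)^\times$ with $N(b)^2\neq\pm1$ in $\mathbb F_p$. There is a prime $\mathfrak l=(a)$ of degree one, lying over a rational prime $l\nmid 2pD_FN\mathfrak n$, whose generator has signs $\epsilon$ and satisfies
$$a\equiv b^2\pmod p,\qquad a\equiv1\pmod{8\mathfrak n}.$$
The character $\xi$ of $F(\sqrt a)/F$ has sign $\epsilon$ and conductor $\mathfrak l$, and it is trivial at the primes above $p$. Since $N\mathfrak l\not\equiv\pm1\pmod p$, the prime $p$ is admissible for the twist $E^\xi$.

An inertia group above $l$ acts non-trivially on exactly one of the $d$ conjugates of $E^\xi[p]$. Since $G_{\mathbb Q}$ permutes the conjugates transitively, they are pairwise non-isomorphic over $\tilde F$. Hence $\operatorname{Ind}_F^{\mathbb Q}E^\xi[p]$ is absolutely irreducible.

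Choose $K$ as in Subsection 1.1 for $E^\xi$, and form $A_1$ and $\Omega_K$ for $E^\xi$. Since $\mu(A_1)\le\operatorname{val}\nu(A_1)$ for every $\nu$, formula (2) and Theorem 2.2 give
$$\mu(A_1)\le\operatorname{val}(\Omega^{\rm Gr}/\Omega_K),$$
where $\Omega^{\rm Gr}$ is the period of $E$ itself.

By Theorem 3.2 and Proposition 4.2, there is a Dirichlet character $\chi$ of $p$-power order with
$$\operatorname{val}\big(L(E^\xi/K,\chi,1)/\Omega^{\rm Gr}\big)<\delta.$$
Lemma 4.5 now gives
$$\operatorname{val}\frac{L(E/F,\xi\chi,1)}{\Omega^\epsilon}+\operatorname{val}\frac{L(E/F,\xi\chi\eta,1)}{\Omega^{-\epsilon}}<\delta.$$
The characters $\xi\chi$ and $\xi\chi\eta$ have signs $\epsilon$ and $-\epsilon$, and their conductors are prime to $p\mathfrak nD_F$. By Lemma 1.3 both terms are non-negative. This proves (i) with $\psi=\xi\chi$.

For (ii), take $\delta=1$ and let $\mathfrak f$ be the conductor of $\psi$. Then $\operatorname{val}\psi(\theta_{\mathfrak f})<1$ by Lemma 1.3. So some coefficient of $\theta_{\mathfrak f}$ is a unit of $\mathbb Z_{(p)}$. $\square$

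**Remark 4.7.** For a fixed curve, Rohrlich's theorem [R2] gives the conclusion of Theorem 4.6 outside a finite set of primes determined by unknown $L$-values. Theorem 4.6 gives it at every admissible prime, whatever the Mordell–Weil rank and the $p$-part of the Tate–Shafarevich group may be.

## References

[AS] A. Ash, G. Stevens, *Modular forms in characteristic ℓ and special values of their L-functions*, Duke Math. J. 53 (1986).

[BGGT] T. Barnet-Lamb, T. Gee, D. Geraghty, R. Taylor, *Potential automorphy and change of weight*, Ann. of Math. 179 (2014).

[BCS] A. Burungale, F. Castella, C. Skinner, *Base change and Iwasawa main conjectures for GL₂*, arXiv:2405.00270.

[CST] L. Cai, J. Shu, Y. Tian, *Explicit Gross–Zagier and Waldspurger formulae*, Algebra Number Theory 8 (2014).

[CV] C. Cornut, V. Vatsal, *Nontriviality of Rankin–Selberg L-functions and CM points*, in L-functions and Galois Representations, Cambridge, 2007.

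[DDT] H. Darmon, F. Diamond, R. Taylor, *Fermat's Last Theorem*, Current Developments in Mathematics, 1995.

[DJR] M. Dimitrov, F. Januszewski, A. Raghuram, *L-functions of GL(2n): p-adic properties and non-vanishing of twists*, Compos. Math. 156 (2020).

[Gr] R. Greenberg, *Iwasawa theory for elliptic curves*, in Lecture Notes in Math. 1716, Springer, 1999.

[Ha] S. Haran, *p-adic L-functions for modular forms*, Compos. Math. 62 (1987).

[Hi] H. Hida, *On the critical values of L-functions of GL(2) and GL(2)×GL(2)*, Duke Math. J. 74 (1994).

[Ho] I. Horozov, *Noncommutative Hilbert modular symbols*, Algebra Number Theory 9 (2015).

[Hu] P.-C. Hung, *On the non-vanishing mod ℓ of central L-values with anticyclotomic twists for Hilbert modular forms*, J. Number Theory 173 (2017); we use the version arXiv:2612.20898.

[KN] D. Kriz, A. C. Nordentoft, *Horizontal p-adic L-functions*, arXiv:2310.20678.

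[Ku] M. Kurihara, *The structure of Selmer groups of elliptic curves and modular symbols*, in Iwasawa Theory 2012, Springer, 2014.

[LZ] D. Loeffler, S. L. Zerbes, *Iwasawa theory for quadratic Hilbert modular forms*, arXiv:2006.14491.

[Lu] W. Luo, *Nonvanishing of L-functions for GL(n, A_Q)*, Duke Math. J. 128 (2005).

[LX] Q. Lv, B. Xie, *Comparison of canonical periods under base change*, arXiv:2512.08599.

[M1] Yu. I. Manin, *Parabolic points and zeta functions of modular curves*, Izv. Akad. Nauk SSSR 36 (1972).

[M2] Yu. I. Manin, *Non-Archimedean integration and Jacquet–Langlands p-adic L-functions*, Russian Math. Surveys 31 (1976).

[Mn] J. Manning, *Patching and multiplicity 2^k for Shimura curves*, Algebra Number Theory 15 (2021).

[MR] B. Mazur, K. Rubin, *Diophantine stability*, Amer. J. Math. 140 (2018).

[MT] B. Mazur, J. Tate, *Refined conjectures of the "Birch and Swinnerton-Dyer type"*, Duke Math. J. 54 (1987).

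[Na] K. Namikawa, *On mod p nonvanishing of special values of L-functions associated with cusp forms on GL₂ over imaginary quadratic fields*, Kyoto J. Math. 52 (2012).

[Ne] J. Nekovář, *Level raising and anticyclotomic Selmer groups for Hilbert modular forms of weight two*, Canad. J. Math. 64 (2012).

[NT] J. Newton, J. Thorne, *Torsion Galois representations over CM fields and Hecke algebras in the derived category*, Forum Math. Sigma 4 (2016).

[PW] R. Pollack, T. Weston, *On anticyclotomic μ-invariants of modular forms*, Compos. Math. 147 (2011).

[RY] M. Radziwiłł, L. Yang, *Non-vanishing of twists of GL₄(A_Q) L-functions*, arXiv:2304.09171.

[R1] D. Rohrlich, *On L-functions of elliptic curves and cyclotomic towers*, Invent. Math. 75 (1984).

[R2] D. Rohrlich, *Nonvanishing of L-functions for GL(2)*, Invent. Math. 97 (1989).

[S1] J.-P. Serre, *Propriétés galoisiennes des points d'ordre fini des courbes elliptiques*, Invent. Math. 15 (1972).

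[S2] J.-P. Serre, *Quelques applications du théorème de densité de Chebotarev*, Publ. Math. IHÉS 54 (1981).

[Sh] G. Shimura, *On the periods of modular forms*, Math. Ann. 229 (1977).

[Sm] A. Smith, *Governing fields and statistics for 4-Selmer groups and 8-class groups*, arXiv:1607.07860.

[Va] V. Vatsal, *Special values of anticyclotomic L-functions*, Duke Math. J. 116 (2003).

[Wa] X. Wan, *The Iwasawa main conjecture for Hilbert modular forms*, Forum Math. Sigma 3 (2015), e18.
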